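\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Banach space isomorphism of reduced group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to isomorphism of Banach spaces, the reduced
$C^*$-algebras of direct products of free groups with an amenable
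group. In particular, the tensor powers of $C^*_r(\bb F_2)$ are
pairwise non-isomorphic. We show that a Banach space isomorphism
between the reduced $C^*$-algebras of two ICC hyperbolic groups forces
each group factor to embed into an amplification of the other. As an
application we obtain a continuum of separable simple exact
$C^*$-algebras which are pairwise non-isomorphic as Banach spaces.
\end{abstract}

\maketitle

\section{Introduction}

By Milutin's theorem, the Banach space $C(X)$ is isomorphic to
$C[0,1]$ for every uncountable compact metric space $X$. The same loss
of information occurs for many operator algebras. Christensen and
Sinclair \cite{cs} proved that the infinite dimensional injective
factors with separable predual are completely isomorphic to each
other. Kirchberg \cite{ki} proved that a separable nuclear
$C^*$-algebra which is not of type I is completely isomorphic to the
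CAR algebra; see the survey \cite{ro}. Outside the nuclear class,
Arias \cite{ar} showed that the algebras $C^*_r(\bb F_n)$, $n\ge2$,
are completely isomorphic, although $K$-theory distinguishes them as
algebras. By results of Pisier \cite{seem}, the von Neumann algebras
of all finite products of non-abelian free groups are isomorphic to
$B(\ell^2)$ as Banach spaces.

These results leave open whether there is a Milutin theorem for the
reduced $C^*$-algebras of such products. The first case is the
question whether $C^*_r(\bb F_2)$ and $C^*_r(\bb F_2\times\bb F_2)$
are isomorphic Banach spaces. We know of no earlier answer, even for
complete isomorphisms. The usual invariants do not help, since both
algebras are exact and have the completely contractive approximation
property. The closest work is that of Gao and Huang \cite{gh}, who
recently showed that isomorphic embeddings of noncommutative
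$L_p$-spaces detect injectivity, by producing embeddings of the
underlying von Neumann algebras. Injectivity does not separate the two
algebras above. Moreover, the dual of a $C^*$-algebra involves all of
its representations, not only the regular one.

In this paper we show that the two spaces are not isomorphic, and we
give the complete classification for products of free groups with an
amenable group. This is done in Section \ref{s2}. The proof has two
parts. The first turns a factorization by bounded normal maps into a
stable embedding of von Neumann algebras. This part is of the same
kind as the results of \cite{gh}, and we claim no priority for that
principle; we prove the form that we need. The second part describes
the von Neumann algebras generated by all representations of the
$C^*$-algebras in question. In Section \ref{s3} we apply both parts to
hyperbolic groups, and show that Kirchberg's theorem fails badly for
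simple exact $C^*$-algebras.

Groups are countable, representations are unital, and $\otimes$ is the
minimal tensor product. A linear map between von Neumann algebras is
called normal if it is $w^*$-continuous. We write $L_a(x)=ax$ and
$R_a(x)=xa$, and denote the hyperfinite $\mathrm{II}_1$ factor by
$\cl R$. If $c$ is a normalized $\bb T$-valued $2$-cocycle on $G$,
then $C^*_r(G,c)\subseteq L(G,c)$ are the twisted group algebras, with
canonical unitaries $u_g$ and trace $\tau$. Cocycles are needed only
for Theorem \ref{cont}. We refer to \cite{bo} and \cite{tak} for
background.

\section{Isomorphic reduced group $C^*$-algebras}\label{s2}

\begin{definition}
(i) An amenable group has \textbf{type} $0$ if it is finite, type $1$
if it is infinite and virtually abelian, and type $2$ otherwise.

(ii) For a $\mathrm{II}_1$ factor $Q$ and a von Neumann algebra $N$ we
write $Q\preceq N$ if there is a non-zero normal $*$-homomorphism
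$Q\to M_k(N)$ for some $k\in\bb N$.

(iii) A group is \textbf{admissible} if it is finitely generated, ICC,
and has a non-elementary hyperbolic quotient.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $G=\bb F_{n_1}\times\dots\times\bb F_{n_m}\times H$ and
$G'=\bb F_{n'_1}\times\dots\times\bb F_{n'_{m'}}\times H'$, where
$m,m'\ge1$, all ranks are finite and at least $2$, and $H,H'$ are
amenable. The following are equivalent:

(i) $C^*_r(G)$ and $C^*_r(G')$ are isomorphic Banach spaces;

(ii) $C^*_r(G)$ and $C^*_r(G')$ are completely isomorphic;

(iii) $m=m'$, and $H$ and $H'$ have the same type.
\end{theorem}

Clearly (ii) implies (i). We first prove that (iii) implies (ii),
writing $\simeq$ for complete isomorphism. This relation respects
minimal tensor products, so by \cite{ar} we may take all ranks equal
to $2$. If $K_0$ has index $k$ in a group $K$, the coset decomposition
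gives $C^*_r(K)\simeq C^*_r(K_0)^{\oplus k}$. If $H$ has finite order
$k$, then
$$C^*_r(\bb F_2)\otimes C^*(H)\simeq C^*_r(\bb F_2)^{\oplus k}\simeq
C^*_r(\bb F_{k+1})^{\oplus k}\simeq C^*_r(\bb F_2).$$
If $H$ has type $1$, then $C^*(H)\simeq C(X)$ for an uncountable
compact metric space $X$, so $C^*(H)\simeq C[0,1]$ by Milutin's
theorem. If $H$ has type $2$, then $C^*(H)$ is nuclear, and is not of
type I by Thoma's theorem. By \cite{ki} it is completely isomorphic to
the CAR algebra. This proves (ii).

\bigskip

For the remaining implication we recall two facts. The first is the
little Grothendieck inequality \cite{ha85}. If $T$ is a $w^*$-to-weak
continuous linear map from a von Neumann algebra into a Hilbert space,
there is a normal state $\chi$ such that
\begin{equation}\label{gt}
\|T(y)\|^2\le 2\|T\|^2\chi(y^*y+yy^*).
\end{equation}
In particular, normal maps between tracial von Neumann algebras are
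uniformly $\|\cdot\|_2$-continuous on bounded sets. The second is a
variational formula \cite{kos}. Let $\varphi$ be a faithful normal
state on $N$, with cyclic vector $\xi$ and modular operator $\Delta$.
Then for $y\in N$ and $t>0$,
\begin{equation}\label{var}
\inf_{x\in N}\varphi\big(x^*x+t(y-x)(y-x)^*\big)
=\langle t\Delta(1+t\Delta)^{-1}y\xi,y\xi\rangle .
\end{equation}
This follows from the spectral theorem, because $N\xi$ is a core for
$\Delta^{1/2}$.

From now on $Q=L(G,c)$, where $G$ is an arbitrary admissible group.
Fix a symmetric, finitely supported probability measure $\mu$ whose
support generates $G$, and a free ultrafilter $\cl U$ on $\bb N$. Let
$$\mm=\lim_{L\to\cl U}\frac1L\sum_{n=1}^L\mu^{*n}.$$
This state on $\ell^\infty(G)$ is invariant under inversion and under
convolution by $\mu$. Averages of bounded operator valued functions
are taken in the $w^*$-topology. Since $Q$ is a factor, the mean
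ergodic theorem gives
\begin{equation}\label{erg}
\mm_g(u_gau_g^*)=\mm_g(u_g^*au_g)=\tau(a)1,\qquad a\in Q.
\end{equation}
For a bounded linear map $S:Q\to Q$ we define
$$\tr(S)=\mm_g\,\tau(S(u_g)u_g^*).$$

The next lemma is a Liouville theorem. We recall a theorem of this
kind, and the idea of proving it by singling out an end letter of a
free word, from OpenAI's work on Hochschild cohomology \cite{oai}. We
do not use the statements of that work.

\begin{lemma}\label{trace}
If $S:Q\to Q$ is normal and $a\in Q$, then $\tr(L_aS)=\tr(SL_a)$ and
$\tr(R_aS)=\tr(SR_a)$.
\end{lemma}

\begin{proof}
Put $\hat S(g)=\tau(S(u_g)u_g^*)$. It suffices to show that
$\mm_k\hat S(kg)$ is independent of $g$ for every contraction $S$.
Indeed, applying this also to $x\mapsto S(x^*)^*$ shows that
$\mm_k\hat S(gk)$ is independent of $g$. This gives the lemma for
$a=u_g$. The general case follows by linearity and
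$\|\cdot\|_2$-continuity on bounded sets.

Let $T(x)=\mm_k\,u_k^*S(u_kx)$ and $f(g)=u_g^*T(u_g)$. Then
$\|T\|\le1$, $\tau(f(g))=\mm_k\hat S(kg)$, and
$f(g)=\sum_h\mu(h)f(hg)$. So if $h_1,h_2,\dots$ are independent with
law $\mu$, then $f(h_n\cdots h_1)$ is a bounded martingale in
$L^2(Q)$, and it converges in mean square. The variance of
$\tau(f(h_n\cdots h_1))$ increases to a limit $\varsigma$. We must
show that $\varsigma=0$.

Let $g_1,\dots,g_r$ be independent with law $\mu^{*n}$. By
\cite[Theorem 1.2]{tt}, applied to a hyperbolic quotient of $G$, the
event $\cl F$ that they freely generate a free group of rank $r$ has
probability tending to $1$ as $n\to\infty$. Let $z_1,\dots,z_r$ be
uniform on $\bb T$, independent of each other and of the $g_i$. Put
$$v_i=z_iu_{g_i},\qquad v_{-i}=v_i^*,\qquad g_{-i}=g_i^{-1},\qquad
\gamma_\ell=\tau(f(g_\ell))-\tau(f(e)),$$
where $\ell\in\{\pm1,\dots,\pm r\}$. The average $\gamma_*$ of the
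$2r$ numbers $\gamma_\ell$ satisfies $\bb E|\gamma_*|^2\le4/r$.

Call a word $w=\ell_1\cdots\ell_k$ simple if the $|\ell_j|$ are
distinct, and let $v_w$ and $g_w$ be the corresponding products.
Summing over simple words of length $k$, define
$$X_k=(2r)^{-k/2}\sum_wv_w,\qquad
Y_k=(2r)^{-k/2}\sum_w\gamma_{\ell_k}v_w .$$
On $\cl F$ the $v_i$ are free Haar unitaries. Multiply out and use
Haagerup's inequality \cite{ha79}, which says that
$\|x\|\le(k+1)\|x\|_2$ for combinations $x$ of reduced words of length
$k$. With $X_0=1$ we get, in operator norm and uniformly in $n$,
\begin{align*}
X_kX_1&=X_{k+1}+X_{k-1}+O(r^{-1/2}), &&k\ge1,\\
X_{k-1}Y_1&=Y_k+\gamma_*X_{k-2}+O(r^{-1/2}), &&k\ge2.
\end{align*}
Also $\|Y_1\|\le4$, $\|X_1\|\le2$, and the distribution of $X_1$ tends
to the semicircle law $\nu$ on $[-2,2]$ as $r\to\infty$.

Let $W_k$ be the orthonormal polynomials of $\nu$, so that
$sW_k(s)=W_{k+1}(s)+W_{k-1}(s)$. Fix real polynomials
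$a=\sum_{k\ge1}a_kW_k$ and $b=\sum_{k\ge1}b_kW_{k-1}$, and put
$x=\sum a_kX_k$ and $y=\sum b_kY_k$. On $\cl F$, the elements $x$ and
$y$ differ from $a(X_1)$ and $b(X_1)Y_1$ by $O(r^{-1/2}+|\gamma_*|)$.
Hence
\begin{equation}\label{upper}
\limsup_{r\to\infty}\limsup_{n\to\infty}|\bb E\,\tau(y^*T(x))|
\le4\|a\|_{C[-2,2]}\|b\|_{L^1(\nu)}.
\end{equation}

We now compute the left side. After integration in the $z_i$, a term
$\tau(v_{w'}^*T(v_w))$ survives only if $w'$ is a rearrangement of
$w=\ell_1\cdots\ell_k$. We have $T(v_w)=v_wf(g_w)$. Since $w$ is
simple, martingale convergence gives $f(g_w)-f(g_{\ell_k})\to0$ in
mean square as $n\to\infty$. So the term with $w'=w$, multiplied by
$\bar\gamma_{\ell_k}$, has expectation tending to $\varsigma$.

Suppose that $w'\ne w$. Then $g_{w'}^{-1}g_w$ leaves every finite set
in probability. Otherwise two independent copies of it would coincide
with probability not tending to $0$, contradicting the freeness of
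$2r$ independent walks. Since the martingale converges, the Fourier
coefficients of $f(g_{\ell_k})$ outside a large finite set are small
in mean square, uniformly in $n$. So these terms tend to $0$.

There are $(2r)^k(1+O(1/r))$ simple words of length $k$, so the left
side of (\ref{upper}) equals $\varsigma|\sum a_kb_k|$. As $b$ is
arbitrary, we obtain
$$\varsigma\Big\|\sum a_kW_{k-1}\Big\|_{C[-2,2]}\le4\|a\|_{C[-2,2]}.$$
The recursion shows that
$W_{k-1}(s)=\int\frac{W_k(s)-W_k(t)}{s-t}\,d\nu(t)$. Evaluating at
$s=0$, we get $\varsigma|\int a(t)t^{-1}d\nu(t)|\le4\|a\|_{C[-2,2]}$
for all odd polynomials $a$. Since $t^{-1}\notin L^1(\nu)$, it follows
that $\varsigma=0$.
\end{proof}

We next show that $\tr$ localizes on small projections. Let $N$ be a
von Neumann algebra, and let $V:N\to Q$ and $U_K:Q\to N$, $K\in\bb N$,
be normal maps with uniformly bounded norms. In the next lemma $C$
denotes constants which depend only on this bound. Let
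$$E:\ell^\infty(\bb N\times G,N)\to N,\qquad
E(F)=\lim_{K\to\cl U}\mm_gF(K,g),$$
and use the same letter for scalar functions. Let $p_1,\dots,p_n$ be a
partition of $1$ into projections of $Q$ with $\tau(p_i)\le t$. Put
$$x_{ij}(g)=p_iu_gp_j,\qquad Y_{ij}(K,g)=U_K(x_{ij}(g)).$$
For a family $Z=(Z_{ij})$ in $\ell^\infty(\bb N\times G,N)$, let
$$\beta(Z)=\sum_{i,j}E\,\tau(V(Z_{ij})x_{ij}^*).$$
By Lemma \ref{trace}, $\beta(Y)=\lim_{K\to\cl U}\tr(VU_K)$.

\begin{lemma}\label{local}
(i) There are projections $e_i,f_i\in N$ with
$\sum_i(e_i+f_i)\le Ct^{-1/2}$ and
$$|\beta(Y)-\beta((f_iY_{ij}))-\beta((Y_{ij}e_i))|\le Ct^{1/4}.$$

(ii) Suppose that a projection $h\in\ell^\infty(\bb N\times G,N)$
satisfies $E(1-h)=0$ and $E(Y_{ij}^*hY_{ij})=0$ for all $i,j$. Then
$|\beta(Y)|\le Ct^{1/4}$.
\end{lemma}

\begin{proof}
The map $y\mapsto p_iV(y)\in L^2(Q)$ has norm at most
$C\tau(p_i)^{1/2}$, and $\sum_j\|x_{ij}\|_2^2=\tau(p_i)$. By
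(\ref{gt}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{rows}
|\beta(Z)|\le C\max_i\Big\|\sum_j
E(Z_{ij}^*Z_{ij}+Z_{ij}Z_{ij}^*)\Big\|^{1/2}.
\end{equation}
Using $y\mapsto V(y)p_j$ instead, we get the same bound with the
maximum over $j$ and the sum over $i$. We call this (\ref{rows}$'$).

By (\ref{erg}),
$\mm(x_{ij}^*x_{ij}+x_{ij}x_{ij}^*)=\tau(p_i)p_j+\tau(p_j)p_i$. Apply
(\ref{gt}) to $x\mapsto U_K(x)\eta$ and $x\mapsto U_K(x^*)^*\eta$ for
unit vectors $\eta$. This gives
$$E(Y_{ij}^*Y_{ij}+Y_{ij}Y_{ij}^*)\le Ct,\qquad
\sum_{i,j}E(Y_{ij}^*Y_{ij}+Y_{ij}Y_{ij}^*)\le C.$$
Let $e_i$ and $f_i$ be the spectral projections of
$\sum_jE(Y_{ij}^*Y_{ij})$ and $\sum_jE(Y_{ij}Y_{ij}^*)$ for the
interval $(\sqrt t,\infty)$. Then $\sum_i(e_i+f_i)\le Ct^{-1/2}$, and
\begin{align*}
\sum_j(1-e_i)E(Y_{ij}^*Y_{ij})(1-e_i)&\le\sqrt t,&
\sum_ie_iE(Y_{ij}^*Y_{ij})e_i&\le C\sqrt t,\\
\sum_j(1-f_i)E(Y_{ij}Y_{ij}^*)(1-f_i)&\le\sqrt t,&
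\sum_if_iE(Y_{ij}Y_{ij}^*)f_i&\le C\sqrt t.
\end{align*}

For (i), apply (\ref{rows}) to $(1-f_i)Y_{ij}(1-e_i)$ and
(\ref{rows}$'$) to $f_iY_{ij}e_i$. For (ii), write
$$Y_{ij}=(1-h)Y_{ij}(1-e_i)+(1-h)Y_{ij}e_i+(1-f_i)hY_{ij}+f_ihY_{ij}.$$
The first two terms satisfy $E(ZZ^*)=0$, and the last two satisfy
$E(Z^*Z)=0$. Moreover $E(hY_{ij}Y_{ij}^*h)=E(Y_{ij}Y_{ij}^*)$, because
$E(1-h)=0$. Now apply (\ref{rows}) to the first and third terms, and
(\ref{rows}$'$) to the others.
\end{proof}

The convolution argument in the following proof is modelled on the
inverse theorem of Gowers and Hatami \cite{gow}. Its last step is the
usual argument from Popa's intertwining theory
\cite[Appendix F]{bo}.

\begin{proposition}\label{finite}
Let $N$ have a faithful normal tracial state $\tau_N$. Suppose that
$U:Q\to N$ and $V:N\to Q$ are normal and $\tr(VU)\ne0$. Then
$Q\preceq N$ or $Q^\op\preceq N$.
\end{proposition}

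\begin{proof}
Call a linear map $\theta:Q\to N$ bibounded if it is bounded both for
the operator norms and for the $L^1$-norms. Such a map is normal and
$L^2$-bounded, and its $L^2$-adjoint $\theta^*:N\to Q$ is bibounded.

\emph{Step 1.} By (\ref{gt}), replacing $V$ by $V(q\cdot q)$, for a
projection $q$ of trace close to $1$, changes $\tr(VU)$ by as little
as we wish. Taking for $q$ a spectral projection of the density of
$\chi$ in (\ref{gt}), we may assume that $V$ is $L^2$-bounded. Put
$T_g=V^*(u_g)\in L^2(N)$ and
$$\rho(y)=\mm_g\,\tau_N(y(T_gT_g^*+T_g^*T_g)).$$
For $\lambda>0$, take a maximal orthogonal family of projections on
each of which $\rho>\lambda\tau_N$. The complement $q$ of their sum
has trace at least $1-\|\rho\|/\lambda$, and $\rho\le\lambda\tau_N$ on
$qNq$. Cutting $V$ once more, we may assume that
$\rho\le\lambda\tau_N$ on $N$.

Define $\theta$ and $\theta'$ by
\begin{align*}
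\tau_N(y\theta(a))&=\tr(VL_yUL_a)=\mm_g\,\tau_N(yU(au_g)T_g^*),\\
\tau_N(y\theta'(a))&=\tr(VR_yUL_a)=\mm_g\,\tau_N(U(au_g)yT_g^*).
\end{align*}
Factor $y=y_1y_2$ with $\|y_i\|_2^2=\|y\|_1$. The bound on $\rho$
shows that both expressions are at most a constant times
$\|a\|\|y\|_1$. Moving $L_a$ to the front by Lemma \ref{trace}, we see
that they are also at most a constant times $\|a\|_1\|y\|$. So
$\theta,\theta':Q\to N$ are bibounded.

\emph{Step 2.} We claim that
\begin{equation}\label{mass}
\mm_g\|\theta(u_g)\|_2^2+\mm_g\|\theta'(u_g)\|_2^2>0.
\end{equation}
Suppose not, and let $\Theta=\theta\oplus\theta'\oplus\tau$, a bounded
map from $L^2(Q)$ into a Hilbert space. Then
$\mm_g\|\Theta(u_g)\|^2=0$. By Lemma \ref{trace}, applied to the
normal map $\Theta^*\Theta$,
$$\mm_g\|\Theta(au_gb)\|^2
=\mm_g\langle\Theta(aa^*u_gb^*b),\Theta(u_g)\rangle=0,
\qquad a,b\in Q.$$

Let $p\in Q$ be a projection and let $\varepsilon>0$. Put
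$F(x)=\|x\|_2^2-\varepsilon^{-1}\|\Theta(x)\|^2$. Choose a selfadjoint
contraction $x\in pQp$ at which $F$ is within $\varepsilon$ of its
supremum over all such contractions. Then
$\|\Theta(x)\|^2\le\varepsilon(1+\varepsilon)$. Let $b=(p-x^2)^{1/2}$
and $y=\frac14b(zu_g+\bar zu_g^*)b$, where $z\in\bb T$. Since
$\pm y\le p-|x|$, both $x\pm y$ are contractions, and the
parallelogram law gives $F(y)\le\varepsilon$. Averaging over $z$ and
$g$ and using (\ref{erg}), we get $\tau(b^2)^2\le8\varepsilon$. So $x$
is close in $\|\cdot\|_2$ to a selfadjoint unitary $v$ of $pQp$, and
$\|\Theta(v)\|$ can be made arbitrarily small. The projections
$p_\pm=(p\pm v)/2$ satisfy
$$\|\Theta(p_+)\|^2+\|\Theta(p_-)\|^2
=\tfrac12\big(\|\Theta(p)\|^2+\|\Theta(v)\|^2\big).$$
By iteration, for every $t>0$ there is a partition $(p_i)$ of $1$ with
$\sum_i\|\Theta(p_i)\|^2\le t^2$. In particular $\tau(p_i)\le t$.

Apply Lemma \ref{local}(i) with $U_K=U$. By Lemma \ref{trace},
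$$|\beta((f_iY_{ij}))|=\Big|\sum_i\tau_N(f_i\theta(p_i))\Big|
\le Ct^{-1/4}\,t,$$
and the same bound holds for $\beta((Y_{ij}e_i))$, with $\theta'$ in
place of $\theta$. Letting $t\to0$ gives $\tr(VU)=0$. This
contradiction proves (\ref{mass}).

\emph{Step 3.} We now have a bibounded map $\theta:Q\to N$ with
$\tr(\theta^*\theta)>0$. Apply Steps 1 and 2 to $U=\theta$ and
$V=\theta^*$. No cutting is needed, since $T_g=\theta(u_g)$ is
bounded. The resulting bibounded maps $\Phi$ and $\Phi'$ satisfy, by
Lemma \ref{trace},
$$\Phi(ab^*)=\mm_g\,\theta(au_g)\theta(bu_g)^*,\qquad
\Phi'(ab^*)=\mm_g\,\theta(bu_g)^*\theta(au_g).$$
Hence $\Phi:Q\to N$ and $\Phi':Q\to N^\op$ are completely positive.
Replacing $N$ by $N^\op$ if necessary, we may assume that
$\mm_g\|\Phi(u_g)\|_2^2>0$.

Write $\Phi(a)=\zeta^*a\zeta$, where $\cl H$ is a Hilbert
$Q$-$N$-bimodule and $\zeta:L^2(N)\to\cl H$ is a bounded right
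$N$-module map. The commutant of the right action on $\cl H$ has its
canonical semifinite trace $\Tr$. The operator $d=\zeta\zeta^*$ has
finite trace, and $\Tr(u_gdu_g^*d)=\|\Phi(u_g)\|_2^2$. By the mean
ergodic theorem, the projection of $d$ onto the $Q$-central vectors of
$L^2(\Tr)$ is non-zero. One of its spectral projections gives a
non-zero sub-bimodule of finite dimension over $N$. After cutting by a
central projection of $N$, this is finitely generated over $N$. Thus
$Q\preceq N$.
\end{proof}

Representations of $C^*$-algebras may generate algebras of type III,
so we have to remove the trace from the hypothesis.

\begin{proposition}\label{core}
Let $N=P\vt I$, where $P$ has a faithful normal tracial state and $I$
is injective with separable predual. Suppose that $U:Q\to N$ and
$V:N\to Q$ are normal and $\tr(VU)\ne0$. Then $Q\preceq P\vt\cl R$ or
$Q^\op\preceq P\vt\cl R$.
\end{proposition}

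\begin{proof}
Let $\varphi$ be the product of the trace of $P$ with a faithful
normal state of $I$, and let $\sigma$ be its modular group. Put
$\kappa_K(y)=\int F_K(s)\sigma_s(y)\,ds$, where $F_K$ is the Fej\'er
kernel with Fourier transform $(1-|r|/K)_+$. Let
$U_K=(\id-\kappa_K)U$. For $y\in N$, the element $y'=y-\kappa_K(y)$
satisfies $y'\xi=\min(K^{-1}|\log\Delta|,1)\,y\xi$. Since
$r^2e^r\le(1+e^r)^2$ for real $r$,
$$\langle\Delta(1+\Delta)^{-1}y'\xi,y'\xi\rangle
\le K^{-2}\varphi(y^*y+yy^*).$$

Fix a partition as in Lemma \ref{local}. By (\ref{var}) we can write
$Y_{ij}(K,g)=a_{ij}+b_{ij}$ with
$\varphi(a_{ij}^*a_{ij}+b_{ij}b_{ij}^*)=O(K^{-2})$, uniformly in $g$.
Let $h(K,g)$ be the spectral projection of $\sum_{i,j}b_{ij}b_{ij}^*$
for $[0,1/K]$. Then $\varphi(1-h)=O(K^{-1})$ and
$$\|hY_{ij}\xi\|\le\|a_{ij}\xi\|+\|hb_{ij}\|=O(K^{-1/2}).$$
As $\varphi$ is faithful, Lemma \ref{local}(ii) applies. Since $t$ is
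arbitrary, $\lim_{K\to\cl U}\tr(VU_K)=0$. So $\tr(V\kappa_KU)\ne0$ for
some $K$.

It remains to factor $\kappa_K$ through a finite algebra. Let
$\widetilde N=N\rtimes_\sigma\bb R=P\vt\widetilde I$ be the continuous
core \cite{tak}, where $\widetilde I$ is the core of $I$. Let $D^{is}$
be the unitaries implementing $\sigma_s$, and let $\hat\sigma$ be the
dual action, so that $\hat\sigma_r(D)=e^{-r}D$. The projection
$q=1_{[0,K]}(\log D)\in\widetilde I$ has finite trace, and
$\int\hat\sigma_r(q)\,dr=K$. Hence
$\Psi(w)=K^{-1}\int\hat\sigma_r(w)\,dr$ defines a normal unital
completely positive map $q\widetilde Nq\to N$. By Plancherel's
theorem, $\Psi(qyq)=\kappa_K(y)$ for $y\in N$. Now apply Proposition
\ref{finite} to $qU(\cdot)q$ and $V\Psi$. We have
$q\widetilde Nq=P\vt q\widetilde Iq$, and $q\widetilde Iq$ is finite
and injective with separable predual. By Connes' theorem it embeds
into $\cl R$.
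\end{proof}

\bigskip

We turn to the second part of the proof. Let
$\Lambda_1,\dots,\Lambda_m$ be non-elementary ICC hyperbolic groups
with cocycles $c_1,\dots,c_m$, and let $H$ be amenable. Put
$\Lambda=\Lambda_1\times\dots\times\Lambda_m\times H$ and
$$B=C^*_r(\Lambda_1,c_1)\otimes\dots\otimes C^*_r(\Lambda_m,c_m)
\otimes C^*(H).$$
Let $M=B''$ in the standard representation on $\ell^2(\Lambda)$, and
let $\cl C$ be the $C^*$-algebra generated by $B$ and $JBJ$. For
$\Sigma\subseteq\{1,\dots,m\}$ let $P_\Sigma$ be the von Neumann
tensor product of the factors $L(\Lambda_i,c_i)$, $i\in\Sigma$. Put
$P=P_{\{1,\dots,m\}}$.

We use the following theorem of Haagerup: if a von Neumann subalgebra
is the range of a completely bounded projection, then it is the range
of a conditional expectation. See \cite[Section 10]{wep} or
\cite[Corollary 22.19 and Theorem 23.7]{pbook}. The next lemma belongs
to the same circle of ideas.

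\begin{lemma}\label{weak}
Let $\pi$ be a representation of $B$ such that $N=\pi(B)''$ has
separable predual, and let $N$ act standardly on $\cl H$. There is a
representation $\varrho$ of $\cl C$ on $\cl H$ with
$\varrho(a)=\pi(a)$ and $\varrho(JaJ)=J\pi(a)J$ for $a\in B$.
\end{lemma}

\begin{proof}
The group $\Lambda$ is weakly amenable \cite{oz08}. So there are
finitely supported Herz--Schur multipliers, of bounded norms, which
tend to $1$ pointwise. They define maps $M\to B$ with the same
completely bounded norms. A cluster point is a completely bounded map
$M\to B^{**}$ extending the inclusion of $B$, and its normal extension
is a projection of $M^{**}$ onto $B^{**}$. By Haagerup's theorem,
$\pi$ extends to a unital completely positive map $\Phi:M\to N$.

Let $\varphi$ be a faithful normal state on $N$, with vector $\xi$ in
the positive cone, and put $\psi=\varphi\circ\Phi$. For a state $\chi$
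on $M$, $a\in B$ and $t>0$, let
$$k_t(\chi,a)=\inf_{x\in M}\chi\big(x^*x+t(a-x)(a-x)^*\big).$$
This is concave and $w^*$-upper semicontinuous in $\chi$. The Schwarz
inequality for $\Phi$ and Kaplansky's theorem show that $k_t(\psi,a)$
equals the quantity (\ref{var}) for $y=\pi(a)$.

We claim that there is a net of faithful normal states $\chi_\alpha$
on $M$ with $k_t(\chi_\alpha,a)\to k_t(\psi,a)$ for all $t$ and $a$.
Fix finitely many pairs $(t_i,a_i)$ and put
$k(\chi)=\sum_ik_{t_i}(\chi,a_i)$. By upper semicontinuity it is
enough to find normal states $\chi_\alpha\to\psi$ with
$\liminf k(\chi_\alpha)\ge k(\psi)$. They can then be made faithful by
mixing them with the trace.

If there are no such states, the Hahn--Banach theorem gives
$z=z^*\in M$ such that $k(\chi)\le\chi(z)$ for all normal states
$\chi$, while $k(\psi)>\psi(z)$. Let $\cl W$ be the set of selfadjoint
$y\in M$ such that
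$$y\ge\sum_i\big(x_i^*x_i+t_i(a_i-x_i)(a_i-x_i)^*\big)
\quad\text{for some }x_i\in M.$$
This set is convex. It is $w^*$-closed by the Krein--\v Smulian
theorem, because a bound on $y$ bounds the $x_i$. A normal functional
which is bounded below on $\cl W$ is positive, and
$\inf_{\cl W}\chi=k(\chi)$ for every state $\chi$. So $z$ cannot be
separated from $\cl W$, that is, $z\in\cl W$. Then
$\psi(z)\ge k(\psi)$, a contradiction. The claim follows.

By (\ref{var}) and the spectral theorem,
$$\langle J\pi(a)^*J\xi,\pi(a)\xi\rangle
=\|\Delta^{1/4}\pi(a)\xi\|^2
=c_0\int_0^\infty k_t(\psi,a)\,t^{-3/2}dt,$$
with an absolute constant $c_0$. The same formula holds for
$\chi_\alpha$ and its vector $\xi_\alpha\in\ell^2(\Lambda)$. The
functions $k_t$ increase with $t$ and are bounded by
$\|a\|^2\min(1,t)$, so the integrals converge. By polarization,
$\langle aJbJ\xi_\alpha,\xi_\alpha\rangle\to
\langle\pi(a)J\pi(b)J\xi,\xi\rangle$ for all $a,b\in B$. Thus the
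state given by $\xi$ is continuous for the norm of $\cl C$. Since
$\xi$ is cyclic, the lemma follows.
\end{proof}

The next proof uses the Akemann--Ostrand property in the manner of
Ozawa and Popa \cite{op}.

\begin{theorem}\label{reps}
If $\pi$ is a representation of $B$ on a separable Hilbert space, then
$$\pi(B)''\cong\bigoplus_{\Sigma\subseteq\{1,\dots,m\}}
P_\Sigma\vt I_\Sigma,$$
where each $I_\Sigma$ is injective or zero. On the summand with
$\Sigma=\{1,\dots,m\}$, the first $m$ tensor factors of $B$ act on $P$
by the regular representation, and $I_\Sigma$ is generated by a
representation of $H$.
\end{theorem}

\begin{proof}
Write $\cl C=\cl C_1\otimes\dots\otimes\cl C_m\otimes\cl C_H$, and let
$\cl K_i$ be the algebra of compact operators on $\ell^2(\Lambda_i)$.
Since $\Lambda_i$ is hyperbolic, there are probability measures
$\eta_x$ on $\Lambda_i$ such that $\|\eta_{sxt}-s\eta_x\|_1\to0$ as
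$x\to\infty$, for all $s,t$ \cite[Section 15.1]{bo}. Define an
isometry by
$$\Upsilon u_x=\sum_y\eta_x(y)^{1/2}\,u_y\otimes u_y^*u_x,$$
and put $\Xi_i(\cdot)=\Upsilon^*(\cdot)\Upsilon$. Then
$$\Xi_i(L_{u_s}\otimes R_{u_t})u_x
=\Big(\sum_y\eta_x(y)^{1/2}\eta_{sxt}(sy)^{1/2}\Big)u_su_xu_t,$$
and the coefficient tends to $1$ as $x\to\infty$. So
$\Xi_i(a\otimes b)-ab\in\cl K_i$ for $a$ in the left, and $b$ in the
right, reduced $C^*$-algebra.

The algebra $\cl C_i$ is irreducible. If it contained no non-zero
compact operator, the product map $a\otimes b\mapsto ab$ would be
min-continuous, and $\Lambda_i$ would be amenable. Hence
$\cl K_i\subseteq\cl C_i$, and $\Xi_i$ maps the minimal tensor product
of the two reduced algebras into $\cl C_i$.

Let $N$, $\cl H$ and $\varrho$ be as in Lemma \ref{weak}, and let
$z_i$ be the projection onto the closed span of
$\varrho(\cl K_i)\cl H$. It commutes with $\varrho(\cl C)$, so it lies
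in $N'\cap N$. Put
$z_\Sigma=\prod_{i\in\Sigma}z_i\prod_{i\notin\Sigma}(1-z_i)$. The
algebra $\bigotimes_{i\in\Sigma}\cl K_i$ acts non-degenerately on
$z_\Sigma\cl H$. Therefore
$$z_\Sigma\cl H=\ell^2\Big(\prod_{i\in\Sigma}\Lambda_i\Big)
\otimes\cl H_\Sigma,\qquad
\varrho|_{z_\Sigma\cl H}=\id\otimes\varrho_\Sigma,$$
where $\varrho_\Sigma$ is a representation of the remaining tensor
factors of $\cl C$ which annihilates $\cl K_i$ for $i\notin\Sigma$.

Let $B_0$ be the product of the remaining tensor factors of $B$, and
let $I_\Sigma=\varrho_\Sigma(B_0)''$. Then
$z_\Sigma N=P_\Sigma\vt I_\Sigma$. Comparing commutants, we get
$I_\Sigma'=\varrho_\Sigma(JB_0J)''$. Tensor the maps $\Xi_i$,
$i\notin\Sigma$, with the product map of the nuclear algebra $C^*(H)$,
and compose with $\varrho_\Sigma$. The result is a completely positive
map on $B_0\otimes JB_0J$ which sends $a\otimes b$ to
$\varrho_\Sigma(a)\varrho_\Sigma(b)$. So this product map is
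min-continuous. The algebra $B_0$ is exact, so it has property C
\cite[Theorem 9.3.1]{bo}. Hence the product map of $I_\Sigma$ and
$I_\Sigma'$ is min-continuous, and $I_\Sigma$ is injective.
\end{proof}

We now combine the two parts.

\begin{proposition}\label{key}
Let $U:Q\to B^{**}$ and $V:B^{**}\to Q$ be normal maps with $VU=\id$.

(i) One of $Q$, $Q^\op$ is $\preceq P\vt\cl R$.

(ii) Suppose that $H$ is abelian, and that neither $Q$ nor $Q^\op$ is
$\preceq P_\Sigma\vt\cl R$ for a proper subset $\Sigma$. Then one of
$Q$, $Q^\op$ is $\preceq P$.

(iii) Suppose in addition that $H$ is trivial, and let $z\in B^{**}$
be the central support of the regular representation. Then
$zU(\cdot)\ne0$.
\end{proposition}

\begin{proof}
The preadjoint of $V$ has separable range. So $V$ is supported on a
direct summand $\pi(B)''$ of $B^{**}$, where $\pi$ acts on a separable
space. Decompose this summand by Theorem \ref{reps}. Then
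$1=\tr(VU)=\sum_\Sigma\tr(VL_{z_\Sigma}U)$, and (i) follows from
Proposition \ref{core}.

In case (ii), Proposition \ref{core} shows that the terms with
$\Sigma$ proper vanish. So the remaining term is non-zero, which also
proves (iii). The corresponding summand is $P\vt L^\infty(X)$ for a
standard probability space $X$. By Proposition \ref{finite}, there is
a non-zero normal $*$-homomorphism of $Q$ or $Q^\op$ into
$M_k(P)\vt L^\infty(X)$. Disintegrate it over $X$ on a separable
weakly dense $C^*$-subalgebra. As $Q$ has a unique trace, almost every
fibre preserves the trace up to a scalar, and so extends normally.
Some such fibre is non-zero.
\end{proof}

If a $C^*$-algebra $A$ is isomorphic to a complemented subspace of
$B$, there are bounded maps $u:A\to B$ and $v:B\to A$ with $vu=\id$.
Their second adjoints give maps $U,V$ as in Proposition \ref{key}
whenever $Q$ is a direct summand of $A^{**}$. This holds, for
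instance, if $A=C^*_r(G,c)$.

Finally, we recall \cite[Proposition 16]{op}. It is stated there for
unital inclusions, but amplifications can be absorbed in $\cl R$.

\begin{theorem}\label{ozpo}
Let $P_0$ be a tensor product of $k$ factors of non-elementary ICC
hyperbolic groups, and let $Q_0$ be a tensor product of $m\ge1$
non-injective $\mathrm{II}_1$ factors. If $Q_0\preceq P_0\vt\cl R$,
then $m\le k$. If $Q_0\vt\cl R\preceq P_0$, then $m<k$.
\end{theorem}

We can now finish the proof of Theorem \ref{main} by showing that (i)
implies (iii). Let $H_0=\{e\}$, $H_1=\bb Z$ and
$H_2=(\bb Z/2)\wr\bb Z$, so that $H_j$ has type $j$. By the
implication already proved, we may assume that the isomorphic algebras
are
$$A=C^*_r(\bb F_2^m\times H_j),\qquad
B=C^*_r(\bb F_2^{m'}\times H_{j'}).$$
Put $Q_m=L(\bb F_2^m)$. Recall that an untwisted group factor is
isomorphic to its opposite.

The trivial character of $H_j$ shows that $Q_m$ is a direct summand of
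$A^{**}$. By Proposition \ref{key}(i) and Theorem \ref{ozpo},
$m\le m'$. By symmetry, $m=m'$. Theorem \ref{ozpo} also shows that
$Q_m\not\preceq P_\Sigma\vt\cl R$ for every proper subset $\Sigma$.
Suppose that $j>j'$, so that $H_{j'}$ is abelian.

If $j=2$, the group $\bb F_2^m\times H_2$ is admissible, and its
factor is $Q_m\vt\cl R$. Proposition \ref{key}(ii) gives
$Q_m\vt\cl R\preceq Q_m$, contradicting Theorem \ref{ozpo}.

If $j=1$, then $j'=0$ and $A=B\otimes C(\bb T)$. The points
$\omega\in\bb T$ give pairwise orthogonal central projections
$z_\omega\in A^{**}$ with $z_\omega A^{**}\cong Q_m$. Let $u:A\to B$
be an isomorphism. The normal map $zu^{**}(\cdot):A^{**}\to zB^{**}$
takes values in an algebra with separable predual. Each element of
$A^*$ vanishes on all but countably many of the summands
$z_\omega A^{**}$. Hence $zu^{**}(\cdot)$ vanishes on some
$z_\omega A^{**}$. This contradicts Proposition \ref{key}(iii).

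By symmetry $j=j'$, and Theorem \ref{main} is proved. \qed

\medskip

The first step of this argument uses only a complemented embedding,
and applies to all hyperbolic factors.

\begin{corollary}
Let $G$ and $G'$ be direct products of $m$ and $m'$ non-elementary ICC
hyperbolic groups. If $C^*_r(G)$ is isomorphic as a Banach space to a
complemented subspace of $C^*_r(G')$, then $m\le m'$. In particular,
the tensor powers of $C^*_r(\bb F_2)$ are pairwise non-isomorphic
Banach spaces.
\end{corollary}

\section{Applications and examples}\label{s3}

In this section we consider a single hyperbolic group. In this case
the Banach space structure of the reduced $C^*$-algebra determines the
group factor up to mutual stable embedding.

\begin{theorem}\label{hyp}
Let $G$ be admissible, let $\Lambda$ be a non-elementary ICC
hyperbolic group, and let $c,c'$ be cocycles on $G$ and $\Lambda$.
Suppose that $C^*_r(G,c)$ is isomorphic as a Banach space to a
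complemented subspace of $C^*_r(\Lambda,c')$. Then
$L(G,c)\preceq L(\Lambda,c')$ or $L(G,\bar c)\preceq L(\Lambda,c')$.
\end{theorem}

\begin{proof}
We have $L(G,c)^\op\cong L(G,\bar c)$. Neither factor is injective, so
neither is $\preceq\cl R$. Apply Proposition \ref{key}(ii) with $m=1$
and $H$ trivial.
\end{proof}

\begin{corollary}\label{inv}
Let $\Gamma$ and $\Lambda$ be non-elementary ICC hyperbolic groups
whose reduced $C^*$-algebras are isomorphic as Banach spaces. Then
each of $L(\Gamma)$, $L(\Lambda)$ embeds into an amplification of the
other. In particular, $\Gamma$ and $\Lambda$ have the same
Cowling--Haagerup constant, and one has the Haagerup property if and
only if the other has it.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{hyp}. The two invariants
are determined by the group factor \cite[Chapter 12]{bo}. They are
unchanged by amplification, and on passing to a subfactor the constant
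does not increase and the Haagerup property persists.
\end{proof}

\begin{example}
Let $\Gamma_n$ be a torsion-free cocompact lattice in
$\mathrm{Sp}(n,1)$, $n\ge2$. Its Cowling--Haagerup constant is $2n-1$
\cite{ch}, while that of $\bb F_2$ is $1$. So the Banach spaces
$C^*_r(\bb F_2)$, $C^*_r(\Gamma_2)$, $C^*_r(\Gamma_3),\dots$ are
pairwise non-isomorphic.
\end{example}

By Kirchberg's theorem, all infinite dimensional separable simple
unital nuclear $C^*$-algebras are completely isomorphic. The situation
changes entirely if nuclearity is weakened to exactness. We use the
separability argument of Connes and Popa, which was applied to
cocycles in \cite{nps}.

\begin{theorem}\label{cont}
There is a continuum of separable, simple, unital, exact
$C^*$-algebras, with unique trace and the completely bounded
approximation property, which are pairwise non-isomorphic as Banach
spaces.
\end{theorem}

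\begin{proof}
Let $\Gamma$ be an infinite torsion-free hyperbolic group with
property (T) and $H_2(\Gamma;\bb R)\ne0$. Random groups of density
between $1/3$ and $1/2$ are examples: they have the first properties,
and an aspherical presentation with more relators than generators
\cite{ol,kk}. Choose a normalized real $2$-cocycle $\omega$ which
takes the value $1$ on some integral $2$-cycle. For $\alpha\in\bb R$
put $c_\alpha=\exp(2\pi i\alpha\omega)$ and
$A_\alpha=C^*_r(\Gamma,c_\alpha)$. These algebras are simple with
unique trace \cite{bk}. They are exact and have the completely bounded
approximation property, because $\Gamma$ is exact and weakly amenable.

It suffices to show that each $A_{\alpha_0}$ is isomorphic to
$A_\alpha$ for only countably many $\alpha$. Suppose otherwise. The
factor $N=L(\Gamma,c_{\alpha_0})\vt\cl R$ is isomorphic to all of its
amplifications. So, by Theorem \ref{hyp}, for uncountably many
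$\alpha$ there is a projective representation $\pi_\alpha$ of $\Gamma$
by unitaries of $N$ with cocycle $c_\alpha$.

Since $L^2(N)$ is separable, we can choose two of these parameters,
with $\alpha-\alpha'\notin\bb Q$, such that $\pi_\alpha$ and
$\pi_{\alpha'}$ are as close as we like in $\|\cdot\|_2$ on a finite
Kazhdan set. The formula
$\rho(g)\eta=\pi_\alpha(g)\eta\pi_{\alpha'}(g)^*$ defines a projective
representation on $L^2(N)$ with cocycle $c_{\alpha-\alpha'}$. The
vector $1\otimes\bar1$ is almost invariant for the unitary
representation $\rho\otimes\bar\rho$, which therefore has a non-zero
invariant vector. Hence $\rho$ has an invariant subspace of some
finite dimension $d\ge1$. Taking determinants, we see that
$c_{d(\alpha-\alpha')}$ is a coboundary. Evaluating it on the chosen
cycle gives $d(\alpha-\alpha')\in\bb Z$, a contradiction.
\end{proof}

We do not know whether the converse of Corollary \ref{inv} holds, that
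is, whether mutual stable embedding of the factors of two hyperbolic
groups implies that their reduced $C^*$-algebras are isomorphic Banach
spaces.

\begin{thebibliography}{99}

\bibitem{ar} A. Arias, \emph{Completely bounded isomorphisms of
operator algebras}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{bo} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{bk} R. S. Bryder and M. Kennedy, \emph{Reduced twisted
crossed products over $C^*$-simple groups}, Int. Math. Res. Not.
(2018).

\bibitem{cs} E. Christensen and A. M. Sinclair, \emph{Completely
bounded isomorphisms of injective von Neumann algebras}, Proc.
Edinburgh Math. Soc. 32 (1989).

\bibitem{ch} M. Cowling and U. Haagerup, \emph{Completely bounded
multipliers of the Fourier algebra of a simple Lie group of real rank
one}, Invent. Math. 96 (1989).

\bibitem{gh} C. Gao and J. Huang, \emph{Isomorphic embeddings and
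subspaces of noncommutative $L_p$-spaces}, arXiv:2611.40414, version
of December 2026.

\bibitem{gow} W. T. Gowers and O. Hatami, \emph{Inverse and stability
theorems for approximate representations of finite groups}, Sb. Math.
208 (2017).

\bibitem{ha79} U. Haagerup, \emph{An example of a non nuclear
$C^*$-algebra, which has the metric approximation property}, Invent.
Math. 50 (1979).

\bibitem{ha85} U. Haagerup, \emph{The Grothendieck inequality for
bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985).

\bibitem{ki} E. Kirchberg, \emph{On subalgebras of the CAR-algebra},
J. Funct. Anal. 129 (1995).

\bibitem{kos} H. Kosaki, \emph{Relative entropy of states: a
variational expression}, J. Operator Theory 16 (1986).

\bibitem{kk} M. Kotowski and M. Kotowski, \emph{Random groups and
property (T): \.Zuk's theorem revisited}, J. London Math. Soc. 88
(2013).

\bibitem{nps} R. Nicoara, S. Popa and R. Sasyk, \emph{On
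$\mathrm{II}_1$ factors arising from $2$-cocycles of $w$-rigid
groups}, J. Funct. Anal. 242 (2007).

\bibitem{ol} Y. Ollivier, \emph{A January 2005 invitation to random
groups}, Ensaios Mat. 10, 2005.

\bibitem{oai} OpenAI, preprint on the vanishing of the Hochschild
cohomology of von Neumann algebras, 2026 (cited from memory, for
attribution only).

\bibitem{oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups},
Groups Geom. Dyn. 2 (2008).

\bibitem{op} N. Ozawa and S. Popa, \emph{Some prime factorization
results for type $\mathrm{II}_1$ factors}, Invent. Math. 156 (2004);
arXiv:math/0302240.

\bibitem{wep} G. Pisier, \emph{On a characterization of the weak
expectation property (WEP)}, arXiv:1907.06224.

\bibitem{pbook} G. Pisier, \emph{Tensor products of $C^*$-algebras and
operator spaces}, Cambridge Univ. Press, 2020.

\bibitem{seem} G. Pisier, \emph{Seemingly injective von Neumann
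algebras}, arXiv:2010.13743.

\bibitem{ro} H. P. Rosenthal, \emph{Banach and operator space
structure of $C^*$-algebras}, Contemp. Math. 321 (2003).

\bibitem{tak} M. Takesaki, \emph{Theory of operator algebras II},
Springer, 2003.

\bibitem{tt} S. J. Taylor and G. Tiozzo, \emph{Random extensions of
free groups and surface groups are hyperbolic}, Int. Math. Res. Not.
(2016).

\end{thebibliography}

\end{document}
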